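# Linear isoperimetric inequalities and effective slim simplices in $(n,\delta)$-hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a coarsely injective space of bounded geometry is $(n,\ast)$-hyperbolic, in the sense of Jørgensen and Lang, if and only if it satisfies a linear isoperimetric inequality in every dimension $k\ge n$. No assumption on the Nagata dimension is made. This gives the analogue of Gromov's isoperimetric gap conjecture for all Helly groups and all hierarchically hyperbolic groups. The proof also shows that these groups have property A. Without bounded geometry we obtain an $m\log m$ filling bound, and a slim simplex theorem whose constant is optimal up to a factor $\log^2(2\lambda)$.

## 1. Introduction

Throughout, $n\ge1$. Put $I=\{\pm1,\dots,\pm(n+1)\}$. A metric space $X$ is *$(n,\delta)$-hyperbolic* [JL] if for every family $(x_i)_{i\in I}$ in $X$ there is a permutation $\alpha\ne-\mathrm{id}$ of $I$ with
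$$\sum_{i\in I} d(x_i,x_{-i})\le\sum_{i\in I} d(x_i,x_{\alpha(i)})+2\delta. \tag{1}$$
It is *$(n,\ast)$-hyperbolic* if this holds for some $\delta$. We write $E(X)$ for the injective hull of $X$. The space $X$ is *coarsely injective* if $E(X)$ lies within finite distance of $X$.

### Previous results

Jørgensen and Lang proved the following.

* **(JL1)** If $X$ is $(n,\delta)$-hyperbolic, so is $E(X)$. Moreover, $X$ is $(n,\ast)$-hyperbolic if and only if $E(X)$ does not contain isometric copies of arbitrarily large cubes $[0,m]^{n+1}\subset\ell_\infty^{n+1}$ [JL, Proposition 4.1, Theorem 1.2].
* **(JL2)** In an $(n,\delta)$-hyperbolic space, $(n+1)$-simplices with $(\lambda,c)$-quasi-isometrically embedded facets are $(1+c)D(n,\delta,\lambda)$-slim [JL, Theorems 1.3, 5.1]. This builds on [KL, GL], and no bound on $D$ is given.
* **(JL3)** A coarsely injective space is $(n,\ast)$-hyperbolic if and only if its asymptotic rank is at most $n$, and if and only if it has the slim simplex property [JL, Theorem 1.4].

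The classical characterization of hyperbolicity missing from this list is the linear isoperimetric inequality. Gromov [Gr, §6.B$_2$] conjectured such an inequality, in dimensions $k$ at least the rank, for proper cocompact CAT(0) spaces. The best general results in these dimensions, mostly phrased for currents, are as follows.

* For spaces with coning inequalities, which include injective spaces, Wenger [We] proved the filling bound $o(m^{1+1/k})$, with no rate. Goldhirsch and Lang [GL] proved a linear bound for cycles of controlled density.
* For CAT(0) spaces of rank two, the exponent $1+\varepsilon$ was obtained for surfaces of fixed genus [DLPS], and for all cycles when the asymptotic Nagata dimension is finite [LSU].
* Peteranderl [Pe] proved the linear inequality in every rank for CAT(0) spaces of finite asymptotic Nagata dimension. Stadler [St] showed that it fails for general CAT(0) spaces.

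### New results

The Rips complex $P_r(X)$ has as simplices the finite subsets of $X$ of diameter at most $r$. We use oriented simplicial chains with integer coefficients, and $|T|$ is the sum of the absolute values of the coefficients of $T$. For a cycle $T$, let $\operatorname{Fill}_r(T)$ be the least $|V|$ over chains $V$ in $P_r$ with $\partial V=T$.

We say that $X$ has *linear $k$-fillings* if for every $r$ there are $r',C$ such that $\operatorname{Fill}_{r'}(T)\le C|T|$ for all $k$-cycles $T$ in $P_r(X)$. This is the coarse form of the linear homological isoperimetric inequality. It is a quasi-isometry invariant, by the usual prism homotopy between maps at bounded distance.

**Theorem A.** *Let $X$ be any $(n,\delta)$-hyperbolic space, let $k\ge n$, and let $r>0$ with $r\ge\delta$. Every $k$-cycle $T$ in $P_r(E(X))$ satisfies*
$$\operatorname{Fill}_r(T)\le C_k\,|T|\log(2+|T|),$$
*where $C_k$ depends only on $k$.*

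*Conversely, if $X$ is not $(n,\ast)$-hyperbolic, there are $n$-cycles $T_m$ in $P_1(E(X))$ with $|T_m|\to\infty$ and $\operatorname{Fill}_r(T_m)\ge c(n,r)|T_m|^{1+1/n}$ for every $r\ge1$, where $c(n,r)>0$.*

A space has *bounded geometry* if it lies within finite distance of a subset $Z$ such that $\sup_x|Z\cap B(x,t)|<\infty$ for every $t$. Our main result is the following.

**Theorem B.** *For a coarsely injective space $X$ of bounded geometry, the following are equivalent:*

1. *$X$ is $(n,\ast)$-hyperbolic;*
2. *$X$ has linear $n$-fillings;*
3. *$X$ has linear $k$-fillings for every $k\ge n$.*

In place of a hypothesis on the Nagata dimension, we prove a covering theorem.

**Theorem C.** *Let $X$ be coarsely injective, $(n,\ast)$-hyperbolic and of bounded geometry. There is $C$ such that for every $s\ge1$, the space $E(X)$ has a cover by sets of diameter at most $Cs$, of multiplicity at most $Cs^{n(n+1)}$, in which every set of diameter at most $s$ lies in some member.*

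Every coarsely injective space of bounded geometry is $(n,\ast)$-hyperbolic for some $n$. Indeed, suppose $E(X)$ is within distance $t$ of $Z$. The vertices of a cube $[0,2t+1]^{n+1}$ in $E(X)$ give $2^{n+1}$ points of $Z$ in a ball of radius $3t+1$. This is impossible for large $n$, so (JL1) applies.

**Corollary.** *Let $\Gamma$ act isometrically, metrically properly and coboundedly on a coarsely injective space. For $k\ge1$, the group $\Gamma$ has linear $k$-fillings if and only if $k$ is at least its asymptotic rank, which is finite. Moreover, $\Gamma$ has Yu's property A.*

This applies to all Helly groups [CCGHO], hence to Garside groups and Artin groups of FC type [HO], and to all hierarchically hyperbolic groups [HHP]. Linear fillings were known for subclasses such as hyperbolic groups [La] and cocompactly cubulated groups [Pe]. To my knowledge, both conclusions are new for general Helly groups, for which finiteness of the asymptotic Nagata dimension is not known.

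Finally, we make (JL2) effective and nearly sharp.

**Theorem D.** *Let $X$ be any $(n,\delta)$-hyperbolic space and $\Sigma$ a Euclidean $(n+1)$-simplex. Let $\phi\colon\partial\Sigma\to X$ satisfy*
$$\lambda^{-1}|u-u'|-c\le d(\phi u,\phi u')\le\lambda|u-u'|+c$$
*on each facet, where $\lambda\ge1$ and $c\ge0$. Then the image of each facet $F$ lies within distance*
$$C_n\,\lambda^2\log^2(2\lambda)\,(\delta+c)$$
*of the image of the union $F'$ of the other facets.*

The factor $\lambda^2$ is necessary. Take $X=\mathbb R$, a regular simplex of edge length $\lambda c$, and $\phi(u)=\lambda\operatorname{dist}(u,F')$. For $n=1$ the bound is known without the logarithms [GS].

I do not know whether the logarithms in Theorems A and D can be removed in general. Gromov's conjecture for CAT(0) spaces is not settled here.

**Method.** All proofs use lexicographic minimization in the injective hull of a finite set. Randomly perturbing its constraints gives Theorems A and D. A deterministic merging procedure gives Theorem C. The use of exponential random shifts is borrowed from [MPX, MPVX]. The idea of deforming a minimal filling and absorbing the resulting term is taken from [Pe].

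In Sections 2–7, unless stated otherwise, **$E$ is an injective $(n,1)$-hyperbolic space**. By (JL1), a rescaling of $E(X)$ is such a space whenever $X$ is $(n,\ast)$-hyperbolic.

## 2. Two consequences of inequality (1)

### Lexicographic minimization

Let $Y=\{y_1,y_2,\dots\}\subset E$ be finite and nonempty. Give $\mathbb R^Y$ the supremum norm, and put
$$\Delta=\{h\in\mathbb R^Y: h(y)+h(z)\ge d(y,z)\text{ for all }y,z\in Y\}.$$
For $x\in E$, the function $d_x=d(x,\cdot)|_Y$ lies in $\Delta$. The pointwise minimal elements of $\Delta$ form the injective hull $E(Y)$, and the inclusion $Y\subset E$ extends to an isometric embedding of $E(Y)$ [JL, §3]. We therefore regard $E(Y)$ as a subset of $E$. Then $d(g,y)=g(y)$ for $g\in E(Y)$ and $y\in Y$.

For $h\in\Delta$, let $G(h)$ be the lexicographically smallest point of the polyhedron $\{g\in\Delta:g\le h\}$. It lies in $E(Y)$. Put $h^*(y)=\max_{w\in Y}(d(y,w)-h(w))$. Then $g=G(h)$ satisfies
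$$g(y_j)=\max\Big\{0,\ h^*(y_j),\ \max_{i<j}\big(d(y_i,y_j)-g(y_i)\big)\Big\}. \tag{2}$$
Indeed, when minimizing the $j$th coordinate we may keep all later coordinates at their upper bounds. The terms $w=y_i$ with $i\le j$ in $h^*(y_j)$ are redundant.

By (2) and induction, **$G$ is 1-Lipschitz**. The definition, the formula and the Lipschitz bound remain valid if $h$ is set equal to $+\infty$ on a fixed subset of $Y$.

Let $h^y$ be $h$ with its value at $y$ replaced by $+\infty$. Define
$$m_y(h)=G(h^y)(y)-h(y),\qquad J(h)=\{y:G(h)(y)=h(y)\}.$$
Each $m_y$ is 2-Lipschitz.

**Lemma 1.** *Let $h,h'\in\Delta$.*

* (a) *$J(h)=\{y:m_y(h)\ge0\}$.*
* (b) *If $J(h)=J(h')=J$, then $\|G(h)-G(h')\|\le\|(h-h')|_J\|$.*
* (c) *At most $n$ points $y$ satisfy $m_y(h)\ge6$.*

*Proof.* Deleting constraints $g(y)\le h(y)$ with $y\notin J(h)$ does not change the minimizer. Otherwise, moving slightly from $G(h)$ towards the new minimizer would give a lexicographically smaller point of the original polyhedron. This proves (b), and shows that $m_y(h)<0$ for $y\notin J(h)$. Conversely, if $m_y(h)<0$, then $G(h^y)\le h$. Hence $G(h)=G(h^y)$ and $y\notin J(h)$. This proves (a).

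Suppose $m_y(h)\ge6$ on a set $J'$ of $n+1$ points. For $u\in[0,3]^{J'}$, extended by zero, (a) gives $G(h+u)=h+u$ on $J'$. So $u\mapsto G(h+u)$ embeds this cube isometrically in $E$. Two distinct facet centres are at distance $3$ if they are opposite, and $3/2$ otherwise. A permutation $\alpha\neq-\mathrm{id}$ differs from $-\mathrm{id}$ in at least two places. Thus (1), applied to the facet centres, gives $3\le2$, a contradiction. ∎

### Ladders

Put $\eta=2n+4$.

**Lemma 2.** *There are no points $z_a,w_a\in E$ and real numbers $r_a,t_a$ ($0\le a\le n$) such that, for all $a,b$,*

* (L1) $d(z_a,w_a)=r_a+t_a$;
* (L2) $d(z_a,z_b)\le r_a+r_b$ *and* $d(w_a,w_b)\le t_a+t_b-\eta$;
* (L3) $d(z_b,w_a)\le r_b+t_a-\eta$ *if* $b<a$, *and* $d(z_b,w_a)\le r_b+t_a+1$ *if* $b>a$.

*Proof.* Put $x_{a+1}=z_a$ and $x_{-(a+1)}=w_a$, with weights $\rho_{a+1}=r_a$ and $\rho_{-(a+1)}=t_a$. Let $\alpha$ be as in (1). By (L1), the $2n+2$ numbers
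$$d(x_i,x_{\alpha(i)})-\rho_i-\rho_{\alpha(i)}$$
have sum at least $-2$. Each of them is at most $1$.

One of them is at most $-\eta$. If $\alpha$ maps some negative index to a negative index, this follows from (L2). Otherwise $\alpha$ exchanges the positive and negative indices, and so induces two permutations of $\{0,\dots,n\}$. One of these is not the identity. It moves some element up and some element down, so (L3) applies.

The sum is therefore at most $2n+1-\eta=-3$, a contradiction. ∎

## 3. Subdividing chains

Fix $k\ge n$ and write $P_r=P_r(E)$. Constants in this section may depend on $k$. Recall that the chain map induced by a simplicial map kills every simplex on which the map is not injective.

Embed $E$ isometrically in a Banach space. By injectivity there is a 1-Lipschitz retraction $\pi$ onto $E$. For a finite set $\sigma\subset E$, put $\hat\sigma=\pi(\operatorname{conv}\sigma)$. This set has the same diameter as $\sigma$, and lies in every ball of $E$ that contains $\sigma$. Fix a total order on $E$.

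Let $L\ge1$ be an integer and $m=(k+1)L$. Parametrize a $j$-simplex $\sigma=\{x_0<\dots<x_j\}$ of $P_L$, where $j\le k+1$, by
$$u\mapsto\pi\Big(x_0+\sum_{i=1}^j\frac{u_i}{m}(x_i-x_{i-1})\Big),\qquad m\ge u_1\ge\dots\ge u_j\ge0.$$
The standard (Freudenthal) triangulation of the unit grid divides the domain into $m^j$ simplices, compatibly with faces. Each has image of diameter at most 1. In degrees at most $k+1$ we obtain a chain map $\operatorname{sd}_L$ from $P_L$ to $P_1$. The chain $\operatorname{sd}_L\sigma$ has its vertices in $\hat\sigma$, and
$$|\operatorname{sd}_L\sigma|\le CL^j. \tag{3}$$

If $\sigma$ is in $P_1$, every finite subset of $\hat\sigma$ is a simplex of $P_1$. Put $H_L=0$ on vertices. Inductively, let $H_L\sigma$ be the cone from a vertex of $\sigma$ over the cycle $\sigma-\operatorname{sd}_L\sigma-H_L\partial\sigma$. Its vertices lie in $\hat\sigma$. For every $k$-cycle $T$ in $P_1$ we get
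$$T-\operatorname{sd}_LT=\partial H_LT,\qquad |H_LT|\le C(L)|T|. \tag{4}$$
In particular, $T$ bounds in $P_1$: cone it off in some $P_L$, subdivide, and use (4).

**Lemma 3.** *Let $T=\sum a_\sigma\sigma=\partial V$ be a $k$-cycle, with $V$ in $P_1$. Suppose $\Psi\colon E\to E$ maps $P_1$ into $P_L$ and moves the vertices of $T$ by at most $\rho$, where $\rho\ge1$. Then*
$$T=\partial\Big(\operatorname{sd}_{L+1}\Psi_\#V+\sum a_\sigma U_\sigma\Big),$$
*where $U_\sigma$ is a chain in $P_1$ with $|U_\sigma|\le C(L)\rho$, whose vertices are within $\rho+1$ of each vertex of $\sigma$.*

*Proof.* Put $l=\lceil\rho\rceil$ and $\Psi_i(x)=\pi\big((1-\frac il)x+\frac il\Psi x\big)$ for $0\le i\le l$. For each simplex $\sigma$ of $T$, the set $\Psi_i\sigma\cup\Psi_{i+1}\sigma$ has diameter at most $L+1$. Summing the prism operators gives chains $Q_\sigma$ in $P_{L+1}$ with $|Q_\sigma|\le(k+1)l$ and $\partial\sum a_\sigma Q_\sigma=T-\Psi_\#T$. Take $U_\sigma=\operatorname{sd}_{L+1}Q_\sigma+H_{L+1}\sigma$. ∎

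## 4. Random flattening and the proof of Theorem A

For a finite nonempty set $Y\subset E$ and numbers $\beta>0$, $0\le\varepsilon\le1$ and $N\ge2$, consider the condition
$$\sum_{y\in Y}e^{-\beta\varepsilon\, d(x,y)}\le N\qquad\text{for all }x\in E. \tag{5}$$
For Theorem A we only need $\varepsilon=0$, in which case it says $|Y|\le N$.

**Proposition 4.** *Let $0<\theta<1$ and $\beta=\theta/(48n)$, and assume (5). Given finitely many simplices of $P_1$ with nonnegative weights, there is a map $\Psi\colon E\to E$ such that:*

* (a) *$\Psi$ maps $P_1$ into $P_{L_0}$, where the integer $L_0$ depends only on $n$;*
* (b) *$d(\Psi x,y)\le(1+\varepsilon)d(x,y)+C(n,\theta)\log N$ for all $x\in E$ and $y\in Y$;*
* (c) *the given simplices on which $\Psi$ takes more than $n+1$ values carry at most a fraction $\theta$ of the total weight.*

*Proof.* Put $R=\beta^{-1}\log(4N/\theta)$. Let $(\xi_y)_{y\in Y}$ be independent exponential random variables of rate $\beta$. For $x\in E$ define
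$$h_x(y)=d(x,y)+\max\{0,\ R+\varepsilon d(x,y)-\xi_y\}.$$
Then $h_x\in\Delta$, and $x\mapsto h_x$ is 2-Lipschitz. Call $x$ *good* if no $m_y(h_x)$ lies in $[-6,6)$.

Fix $x$, and write $m_y=m_y(h_x)$ and $a_y=R+\varepsilon d(x,y)$. Then $m_y=c_y+\min\{\xi_y,a_y\}$, where $c_y$ is independent of $\xi_y$. For every real $t$ we have $\mathbb P(\xi_y\ge t)\le e^{12\beta}\mathbb P(\xi_y\ge t+12)$. Hence
$$\mathbb P(m_y\ge-6)\le e^{12\beta}\,\mathbb P(c_y+\xi_y\ge6)\le e^{12\beta}\big(\mathbb P(m_y\ge6)+e^{-\beta a_y}\big).$$
Subtract $\mathbb P(m_y\ge6)$ and sum over $y$. Lemma 1(c) gives $\sum_y\mathbb P(m_y\ge6)\le n$. Together with (5), this yields
$$\mathbb P(x\text{ is not good})\le n(e^{12\beta}-1)+e^{12\beta}e^{-\beta R}N\le24n\beta+\theta/2=\theta .$$
We can therefore fix $(\xi_y)$ so that the given simplices with no good vertex carry at most a fraction $\theta$ of the weight.

For each $J\subset Y$, partition $\mathbb R^J$ into sets of diameter at most $b_n$, an integer depending only on $n$. When $|J|\le n$, use a standard brick partition, so that each set of diameter at most 2 meets at most $n+1$ parts.

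Label $x\in E$ by the set $J=J(h_x)$ together with the part containing $h_x|_J$. Choose one point for each label that occurs. Put $\Psi(x)=G(h_{\bar x})$, where $\bar x$ is the chosen point with the same label as $x$. Lemma 1(b) gives $d(\Psi x,G(h_x))\le b_n$. This proves (a), with $L_0=2b_n+2$. It also proves (b), because
$$d(G(h_x),y)\le h_x(y)\le(1+\varepsilon)d(x,y)+R.$$

Suppose a simplex $\sigma$ of $P_1$ has a good vertex $x$. For $x'\in\sigma$ we have $|m_y(h_{x'})-m_y(h_x)|\le4$. By Lemma 1(a) and (c), the set $J(h_{x'})$ is the same for all $x'\in\sigma$ and has at most $n$ elements. So at most $n+1$ labels occur on $\sigma$. This proves (c). ∎

For $\omega\colon E\to(0,\infty)$, put $\big|\sum a_\sigma\sigma\big|_\omega=\sum|a_\sigma|\max_\sigma\omega$.

**Proposition 5.** *Given $k\ge n$ and $\kappa\ge1$, there are constants $\beta>0$ and $C_1,C_2\ge2$, depending only on $n,k,\kappa$, with the following property. Assume (5) and put $\rho=C_1\log N$. Suppose that $\omega(x')\le\kappa\,\omega(x)$ whenever*
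$$d(x',y)\le(1+\varepsilon)d(x,y)+\rho\qquad\text{for all }y\in Y. \tag{6}$$
*Then every $k$-cycle $T$ in $P_1(Y)$ bounds a chain $V$ in $P_1(E)$ with $|V|_\omega\le C_2\,\rho\,|T|_\omega$.*

*Proof.* Let $V=\sum b_\tau\tau$ be any filling of $T$ in $P_1$. Apply Proposition 4 with the weights $|b_\tau|\max_\tau\omega$ and a number $\theta$ chosen below. Let $\rho_0\ge1$ be the additive term in part (b), and choose $C_1$ so that $\rho\ge\rho_0+2$. By (b), $\Psi$ moves points of $Y$ by at most $\rho_0$. Lemma 3 gives a new filling
$$V'=\operatorname{sd}_{L_0+1}\Psi_\#V+\sum a_\sigma U_\sigma .$$

Every vertex $x'$ of $\operatorname{sd}_{L_0+1}\Psi_\#\tau$ satisfies (6) for each $x\in\tau$. Likewise, every vertex of $U_\sigma$ satisfies (6) for each $x\in\sigma$. Since $\tau$ has $k+2>n+1$ vertices, $\Psi_\#\tau=0$ except for the simplices counted in part (c). Therefore
$$|V'|_\omega\le C\kappa\,\theta\,|V|_\omega+C\kappa\,\rho\,|T|_\omega,$$
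where $C\ge1$ depends only on $n$ and $k$, and in particular not on $\theta$.

Take $\theta=1/(2C\kappa)$. The infimum of $|V|_\omega$ over all fillings is then at most $2C\kappa\rho|T|_\omega$, so $C_2=3C\kappa$ works. ∎

**Proof of Theorem A.** Rescale so that $r=1$, and let $T\neq0$. Apply Proposition 5 with $Y$ the vertex set of $T$, $\omega\equiv1$, $\kappa=1$, $\varepsilon=0$ and $N=(k+1)|T|$. Since $n\le k$, the constant can be taken to depend only on $k$.

For the converse, (JL1) gives a cube $[0,m]^{n+1}$ in $E(X)$ for every integer $m\ge1$. Let $T_m$ be the boundary of its standard triangulation, so that $|T_m|=2(n+1)!\,m^n$. The cube is injective, so $E(X)$ has a 1-Lipschitz retraction onto it.

To each oriented $(n+1)$-simplex of $P_r(E(X))$, assign the signed volume of the affine simplex spanned by the images of its vertices. This has absolute value at most $r^{n+1}$. By Stokes' theorem, the sum over any filling of $T_m$ is $m^{n+1}$. Hence $\operatorname{Fill}_r(T_m)\ge(m/r)^{n+1}$. ∎

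## 5. Covers of polynomial multiplicity

Fix an integer $s\ge\eta$ and a finite ordered set $Y\subset E$. We attach to each $x\in Y$ a set $S(x)$ of polynomially many points. We then show that, as $x$ ranges over any set of diameter at most $s$, the sets $S(x)$ all come close to one point.

For $h\in\mathbb R^Y$ with $h-s\in\Delta$, write $g=G(h)$. For $1\le j\le|Y|$ and $t\ge0$ define the pointwise maximum
$$M_{j,t}(h)=\max\Big\{h-s,\ \ \max_{i<j}\big(d_{y_i}-g(y_i)\big),\ \ d_{y_j}-g(y_j)-t\Big\}.$$
Each map $M_{j,t}$ is 1-Lipschitz. Since $d_y-g(y)\le g\le h$, we have $h-s\le M_{j,t}(h)\le h$. The family $\mathcal M(h)=\{M_{j,t}(h)\}_{j,t}$ is totally ordered by the pointwise order.

**Lemma 6.** *There is a subset $\mathcal M'(h)\subset\mathcal M(h)$ with at most $(2s)^{n+1}$ elements such that every member of $\mathcal M(h)$ is within $\eta$ of one of them.*

*Proof.* Otherwise there is a set $I_0\subset\mathcal M(h)$ of $(2s)^{n+1}$ functions at mutual distances greater than $\eta$. We construct $I_0\supset I_1\supset\dots\supset I_{n+1}$ with $|I_a|\ge(2s)^{n+1-a}$. Write $f_a=\min I_a$.

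Suppose $I_a$ is given, with $a\le n$. Comparing its two smallest elements gives $w_a\in Y$ such that
$$f(w_a)>f_a(w_a)+\eta\qquad\text{for all }f\in I_a\setminus\{f_a\}.$$
These values lie in an interval of length $s$. So there is $I_{a+1}\subset I_a\setminus\{f_a\}$, of size at least $(|I_a|-1)/s\ge|I_a|/(2s)$, on which $f(w_a)$ varies by at most 1.

Put $t_a=f_{a+1}(w_a)$. Then
$$t_a>f_a(w_a)+\eta\ge h(w_a)-s+\eta. \tag{7}$$
The maximum defining $f_{a+1}(w_a)$ is therefore attained by a term $d_{z_a}-r_a$, where $z_a\in Y$, $r_a\ge g(z_a)$ and $d_{z_a}-r_a\le f_{a+1}$. This gives (L1). Condition (L2) follows from $g\in\Delta$, $h-s\in\Delta$ and (7).

Finally, $d(z_b,w_a)-r_b\le f_{b+1}(w_a)$. For $b<a$ this is at most $f_a(w_a)<t_a-\eta$. For $b>a$ it is at most $t_a+1$, because $f_{b+1}\in I_{a+1}$. So (L3) holds, contradicting Lemma 2. ∎

For $x\in Y$ define
$$S_0(x)=\{d_x+(n+1)s\},\qquad S_{a+1}(x)=\bigcup_{h\in S_a(x)}\mathcal M'(h)\quad(0\le a<n).$$
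Every $h\in S_a(x)$ satisfies $d_x+(n+1-a)s\le h\le d_x+(n+1)s$, so the definition makes sense. Put $S(x)=G\big(S_0(x)\cup\dots\cup S_n(x)\big)\subset E$. Then
$$S(x)\subset B(x,(n+1)s),\qquad |S(x)|\le(n+1)(2s)^{n(n+1)}. \tag{8}$$

**Lemma 7.** *If $A\subset Y$ is nonempty and $\operatorname{diam}A\le s$, then some point of $E$ is within $(2n+1)\eta$ of $S(x)$ for every $x\in A$.*

*Proof.* We run a procedure in rounds $a=0,\dots,n$. In round $a$ we have functions $h^a_x$, for $x\in A$, such that
$$h_x^a\ge d_x+(n+1-a)s,\qquad \|h^a_x-h^a_{x'}\|\le s,\qquad \operatorname{dist}(h^a_x,S_a(x))\le2a\eta. \tag{9}$$
We start with $h_x^0=d_x+(n+1)s$.

*The procedure.* Write $g^a_x=G(h^a_x)$. If the set $\{g^a_x:x\in A\}$ has diameter at most $\eta$, then any of its points satisfies the lemma, and we stop.

Otherwise, let $j_a$ be the first index $j$ for which $g^a_x(y_j)$ varies by more than $\eta$ as $x$ ranges over $A$. Put $z_a=y_{j_a}$. Let $x_a$ maximize, and $x_a'$ minimize, $g^a_x(z_a)$ over $A$. Set
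$$h^a=h^a_{x_a},\qquad g^a=g^a_{x_a},\qquad r_a=g^a(z_a),\qquad q_a=\max_{i\le j_a}\big(d_{y_i}-g^a(y_i)\big).$$
Then $q_a\le g^a\le h^a$ and
$$g^a_{x'_a}(z_a)<r_a-\eta. \tag{10}$$

If $a<n$, define $h^{a+1}_x=\max\{h^a_x-s,\ q_a\}$. The first two conditions in (9) persist. By the choice of $j_a$, the function $h_x^{a+1}$ is within $\eta$ of $M_{j_a,t}(h^a_x)$, where $t=r_a-g^a_x(z_a)\ge0$. Since $M_{j_a,t}$ is 1-Lipschitz, the third condition persists as well.

Suppose the procedure does not stop in any of the rounds $0,\dots,n$. We derive a contradiction with Lemma 2.

*Coordinates that have been treated stay fixed.* By (9), for $a<n$ and all $x\in A$,
$$q_a\le h^{a+1}_x\le h^a. \tag{11}$$
Hence $(h^a)^*(y_i)\le(h^{a+1}_x)^*(y_i)\le g^a(y_i)$ for $i\le j_a$. Formula (2) and induction on $i$ give $g^{a+1}_x(y_i)=g^a(y_i)$ for $i\le j_a$. It follows that $j_{a+1}>j_a$. Together with (11), this shows that for $a<b$ and $x\in A$,
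$$g^b(z_a)=r_a,\qquad q_a\le q_b\le h^b,\qquad g^b_x\le h^b_x\le h^a. \tag{12}$$

*Each round produces a pair satisfying (L1).* By (10), $r_a>0$. For $i<j_a$ we have
$$d(y_i,z_a)-g^a(y_i)\le d(y_i,z_a)-g^a_{x'_a}(y_i)+\eta\le g^a_{x'_a}(z_a)+\eta<r_a.$$
So (2) forces $r_a=(h^a)^*(z_a)$. Thus there is $w_a\in Y$ with $d(z_a,w_a)=r_a+t_a$, where $t_a=h^a(w_a)$.

*The remaining conditions.* For $a\le b$ we have $d(z_a,z_b)\le g^b(z_a)+g^b(z_b)=r_a+r_b$. By (9), $t_a\ge d(x_a,w_a)+s$, so
$$d(w_a,w_b)\le(t_a-s)+s+(t_b-s)\le t_a+t_b-\eta.$$
This is (L2). For $a<b$, (10) and (12) give
$$d(z_a,w_b)\le r_a+q_a(w_b)\le r_a+t_b,$$
$$d(z_b,w_a)\le g^b_{x_b'}(z_b)+g^b_{x_b'}(w_a)\le r_b-\eta+t_a.$$
After reversing the order of the indices, this is (L3). This contradicts Lemma 2. ∎

**Proof of Theorem C.** Let $E$ be the rescaled hull $E(X)$. It has bounded geometry; let it lie within distance $t_0$ of a set $Z$ as in the definition. It suffices to treat integers $s\ge\eta$.

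For finite $Y\subset E$ and $x\in Y$, let $\Lambda_Y(x)$ be the set of points of $Z$ within $(2n+1)\eta+t_0$ of $S(x)$. By (8),
$$\Lambda_Y(x)\subset Z\cap B(x,Cs),\qquad|\Lambda_Y(x)|\le Cs^{n(n+1)},$$
with $C$ independent of $Y$, $x$ and $s$. By Lemma 7, $\bigcap_{x\in A}\Lambda_Y(x)\ne\emptyset$ whenever $A\subset Y$ has diameter at most $s$.

Each set $Z\cap B(x,Cs)$ is finite. Tychonoff's theorem therefore gives sets $\Lambda(x)$, for all $x\in E$, with the same bounds and with the intersection property for every finite $A\subset E$ of diameter at most $s$. Since the sets $\Lambda(x)$ are finite, the property extends to infinite $A$. The sets
$$U_z=\{x\in E:z\in\Lambda(x)\}\subset B(z,Cs),\qquad z\in Z,$$
form the required cover. ∎

## 6. The linear inequality

In this section $E$ has bounded geometry. Constants may depend on $E$ and on the dimension, but not on $R$ unless indicated. The next lemma applies the exponential shift argument of [MPX, MPVX] to our covers.

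**Lemma 8.** *For $j\ge1$ and $R\ge2$ there is a random map $\Pi\colon E\to Z$ with $d(x,\Pi x)\le CR$ such that, for every $j$-simplex $\sigma$ of $P_1$,*
$$\mathbb P(\Pi\text{ is injective on }\sigma)\le C\Big(\frac{\log R}{R}\Big)^j.$$

*Proof.* Take the cover above for $s=2R$, and let $K=CR^{n(n+1)}$ bound $|\Lambda(x)|$. The functions $u_z(x)=\min\{R,d(x,E\setminus U_z)\}$ are 1-Lipschitz. They vanish unless $z\in\Lambda(x)$, and for each $x$ one of them equals $R$.

Let $(\xi_z)_{z\in Z}$ be independent exponential variables of rate $\gamma=R^{-1}\log(KR^j)$. Let $\Pi(x)$ be the point $z\in\Lambda(x)$ that maximizes $u_z(x)+\xi_z$, with ties broken by a fixed order.

Put $\Lambda_\sigma=\bigcup_{x\in\sigma}\Lambda(x)$. Except with probability at most $(j+1)Ke^{-\gamma R}=(j+1)R^{-j}$, we have $\xi_z<R$ for all $z\in\Lambda_\sigma$. In that case $\Pi(x)$ maximizes $u_z(x)+\xi_z$ over all of $\Lambda_\sigma$, for each $x\in\sigma$.

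Fix $x_0\in\sigma$ and consider the scores $v_z=u_z(x_0)+\xi_z$, for $z\in\Lambda_\sigma$. In the case just described, each $\Pi(x)$ with $x\in\sigma$ has score within 2 of the largest. So if $\Pi$ is injective on $\sigma$, the $j+1$ largest scores are within 2 of each other.

To bound the probability of this last event, condition on the set of indices of the $j$ largest scores and on all the other scores. Let $t$ be the largest of the latter. The top $j$ scores are then independent, each conditioned only to exceed $t$. Each is at most $t+2$ with probability at most $1-e^{-2\gamma}\le2\gamma$. The probability in the lemma is thus at most $(j+1)R^{-j}+(2\gamma)^j$. ∎

**Proof of Theorem B.** By quasi-isometry invariance we may replace $X$ by $E(X)$ in conditions 2 and 3. Clearly 3 implies 2, and 2 implies 1 by the converse part of Theorem A.

Assume that $X$ is $(n,\delta)$-hyperbolic, and let $k\ge n$. Given $r>\delta$, rescale so that $r=1$. Let $T$ be a $k$-cycle in $P_1$, and let $V$ be a filling with $|V|=\operatorname{Fill}_1(T)$. By Lemma 8 with $j=k+1$, some realization of $\Pi$ satisfies
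$$|\Pi_\#V|\le C(\log R/R)^{k+1}|V|.$$
Add the prism between $T$ and $\Pi_\#T$. This gives a filling $W$ of $T$ in $P_L$, where $L=\lceil CR\rceil$, with
$$|W|\le C(\log R/R)^{k+1}|V|+(k+1)|T|.$$

For each simplex $\tau$ of $W$, the $k$-cycle $\operatorname{sd}_L\partial\tau$ has norm at most $CR^k$, by (3). By Theorem A it has a filling in $P_1$ of norm at most $CR^k\log R$. Summing these fillings with the coefficients of $W$ gives a filling of $\operatorname{sd}_LT$. By (4) and the minimality of $V$,
$$|V|\le CR^k(\log R)\,|W|+C(R)|T|\le C\,\frac{(\log R)^{k+2}}{R}\,|V|+C'(R)\,|T|.$$
Fix $R$, independently of $T$, so large that the coefficient of $|V|$ on the right is at most $1/2$. Then $|V|\le2C'(R)|T|$. ∎

**Proof of the Corollary.** An orbit shows that the space $X$ has bounded geometry. The action extends to the geodesic space $E(X)$, so $\Gamma$ is quasi-isometric to $X$ by the Švarc–Milnor lemma. The statement on fillings follows from Theorem B and (JL3).

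Now apply Lemma 8 with $j=1$, and let $\mu_x$ be the law of $\Pi(x)$. It is a probability measure on $Z\cap B(x,CR)$. Since $E$ is geodesic,
$$\|\mu_x-\mu_{x'}\|_1\le C\lceil d(x,x')\rceil\frac{\log R}{R}.$$
As $R$ is arbitrary, this is property A for $Z$ in its standard formulation by probability measures. Hence $\Gamma$ has property A. ∎

## 7. Slim simplices: proof of Theorem D

Constants in this section depend only on $n$. We may rescale $X$ and $\Sigma$ by the same factor. So it suffices to prove the bound $C\lambda^2\log^2(2\lambda)$ when $\delta+c\le1/2$. (If $\delta+c=0$, let the factor tend to infinity.) Put $E=E(X)$.

**Step 1: a cycle.** Cut the faces of $\partial\Sigma$ by a grid in $\mathbb R^{n+1}$ whose cubes have diameter $1/(2\lambda)$, and subdivide barycentrically. This gives a triangulation $\mathcal K$ with at most $C$ simplices in each cube. The image of each simplex has diameter at most 1.

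Let $Y$ be the image of the vertex set, and let $T=\phi_\#[\partial\Sigma]$, an $n$-cycle in $P_1(Y)$. For $t\ge1$, the preimage of a ball of radius $t$ meets each facet in a set of diameter at most $3\lambda t$. Hence
$$\#\{\text{simplices of }\mathcal K\text{ with a vertex mapped into }B(x,t)\}\le C(\lambda^2t)^{n+1}. \tag{13}$$
It suffices to bound $d(x_0,\phi(F'))$ for $x_0=\phi(u_0)$, where $u_0\in F$ is a vertex of $\mathcal K$.

**Step 2: a filling that stays close to $Y$ near $x_0$.** Put $q=n+2$ and $\kappa=3\cdot5^q$. Take the constants of Proposition 5 for $k=n$. Let $p\ge1$ be chosen below, and put $\varepsilon=1/p$. By (13), condition (5) holds with $N=C(\lambda^2p)^{n+1}$. Put $\rho=C_1\log N$ and $b=p\rho\ge1$, and define
$$a(x)=b+d(x,Y),\qquad v(x)=\frac{b+d(x,x_0)}{a(x)}\ge1,\qquad\omega(x)=\Big(\frac{a(x)}b\Big)^pv(x)^{-q}.$$

If $x,x'$ satisfy (6), then $a(x')\le(1+1/p)a(x)$ and $d(x,x')\le3a(x)$. Therefore $v(x)\le2v(x')+3\le5v(x')$, and $\omega(x')\le\kappa\,\omega(x)$.

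On $Y$ we have $\omega=(1+d(\cdot,x_0)/b)^{-q}$. Summing (13) over dyadic annuli gives $|T|_\omega\le C(\lambda^2b)^{n+1}$. By Proposition 5, $T$ has a filling $V$ in $P_1$ with
$$|V|_\omega\le C(\lambda^2b)^{q}.$$

Put $D=12\lambda^2b$. Suppose a vertex $x$ of $V$ satisfies $d(x,x_0)\le D$ and $d(x,Y)\ge b$. Then $\omega(x)\ge2^p(7\lambda^2)^{-q}$. Since the coefficients of $V$ are integers, it follows that $2^p\le C(\lambda^4b)^q$. But $b\le Cp\log(2\lambda p)$, so this is false for $p=C_3\log(2\lambda)$ with $C_3=C_3(n)$ large.

Fix this $p$. Then $b\le C\log^2(2\lambda)$, and every vertex of $V$ in $B(x_0,D)$ belongs to
$$\Omega=\{x\in B(x_0,D):d(x,Y)\le b\}.$$

**Step 3: a degree argument.** We claim that $d(x_0,\phi(F'))\le D+b$, which proves the theorem. Suppose not.

For $x\in\Omega$, choose a vertex $\psi(x)$ of $\mathcal K$ with $d(\phi\psi x,x)\le b$. Necessarily $\psi(x)\in F$. Likewise, every vertex $u$ with $\phi(u)\in\Omega$ lies in $F$. For such $u$, and for $x,x'\in\Omega$ with $d(x,x')\le1$, the quasi-isometry inequalities give
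$$|\psi x-\psi x'|\le4\lambda b,\qquad|\psi\phi u-u|\le2\lambda b,\qquad d(x,x_0)\le\lambda|\psi x-u_0|+2b. \tag{14}$$

Identify the affine hull of $F$ with $\mathbb R^n$. Choose $u_*\in\mathbb R^n$ with $|u_*-u_0|\le1$, outside the affine span of any $n$ vertices of $\mathcal K$ in $F$. Define an $n$-cochain $\zeta$ on $P_1$ as follows. If $\tau\subset\Omega$ and the affine simplex spanned by $\psi(\tau)$ contains $u_*$, put $\zeta(\tau)=\pm1$ according to its orientation. Otherwise put $\zeta(\tau)=0$.

If $\zeta(\tau)\ne0$, then (14) shows that every $x\in\tau$ satisfies
$$|\psi x-u_0|\le5\lambda b,\qquad d(x,x_0)\le7\lambda^2b. \tag{15}$$
Any simplex $\sigma$ of $V$ having such a face lies in $B(x_0,D)$, and hence in $\Omega$. The boundary of an affine $(n+1)$-simplex in $\mathbb R^n$ covers a generic point algebraically zero times, so $\zeta(\partial\sigma)=0$. Consequently $\zeta(T)=\zeta(\partial V)=0$.

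Now let $B\subset\mathbb R^n$ be the closed ball of radius $10\lambda b$ about $u_0$. The set $\phi(B\cap F)$ lies within $11\lambda^2b$ of $x_0$. So $B$ misses $\partial F\subset F'$, and $B\subset F$. The vertices of every simplex of $\mathcal K$ meeting $B$ are mapped into $\Omega$.

The piecewise affine extension $\chi$ of the vertex map $\psi\phi$ is therefore defined on $B$. By (14) it moves points by at most $2\lambda b$, so $\deg(\chi,B,u_*)=1$. By (14) and (15), every simplex of $\mathcal K$ that contributes to $\zeta(T)$ lies within $7\lambda b$ of $u_0$. Hence $\zeta(T)=\pm\deg(\chi,B,u_*)=\pm1$, a contradiction. ∎
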